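\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Lower bounds for eigenfunctions along hypersurfaces]{Lower bounds for eigenfunctions on hyperbolic manifolds along hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke-Maass form with spectral parameter $\lambda$ on a compact congruence hyperbolic $3$-manifold defined by a quadratic form. We prove that the $L^2$-norm of $\psi$ on a fixed totally geodesic disc, however small, is $\gg(\log\lambda)^{-2-\varepsilon}$, unless the lattice and the reflection in the disc generate a discrete group. We also prove the lower bound $\lambda^{-\varepsilon}$ for a $C^\infty$-open and $C^1$-dense set of smooth surfaces. Both results come from estimates that hold for all eigenfunctions in all dimensions.
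\end{abstract}
\maketitle

\section{Introduction}

Let $X=\Gamma\backslash\BH^n$ be a compact oriented hyperbolic manifold. Let $\psi$ satisfy $\Delta\psi+((n-1)^2/4+\lambda^2)\psi=0$ and $\|\psi\|_2=1$, with $\lambda$ large. The restriction of $\psi$ to a hypersurface $Y$ is expected to oscillate rapidly and to have size about $1$, unless a symmetry forces it to vanish.

The oscillation is measured by the periods $P_Y(\psi,b)=\int_Yb\psi$ with $b\in C_c^\infty(Y)$, which are $O(1)$ by Zelditch \cite{Ze}. For Hecke-Maass forms and totally geodesic surfaces in arithmetic $3$-manifolds, Hou \cite{Hou} proved
\begin{equation}\label{hou}
P_Y(\psi,b)\ll\lambda^{-1/74+\varepsilon},
\end{equation}
whether or not $Y$ is closed. This paper concerns the other half of the expectation. We ask whether
\[
\|\psi\|_{L^2(Y)}=\sup_{\|b\|_2=1}|P_Y(\psi,b)|
\]
can be small.

Bourgain and Rudnick \cite{BR} proved uniform lower bounds for curved analytic hypersurfaces in flat tori of dimensions $2$ and $3$. Ghosh, Reznikov and Sarnak \cite{GRS} treated closed horocycles and the axis of symmetry of the modular surface. For asymmetric hypersurfaces, the theorems of Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} give lower bounds along a subsequence of density one.

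For the full sequence, the general results involve the Cauchy data $(\psi,\lambda^{-1}\partial_\nu\psi)$. See Christianson, Toth and Zelditch \cite{CTZ}, and Galkowski and Zelditch \cite{GZ}. Galkowski and L\'eautaud \cite{GL} proved an exponentially small lower bound for the Cauchy data on any manifold. They conjectured that either component suffices when the second fundamental form is definite.

To dispense with the normal derivative, one has to exclude symmetries. We call a totally geodesic hypersurface of $\BH^n$ a \emph{plane}, and a ball in a plane a \emph{totally geodesic disc}. We regard $\psi$ as a function on $\BH^n$. A plane with reflection $r$ is a \emph{mirror} if $\langle\Gamma,r\rangle$ is discrete. Infinitely many eigenfunctions vanish on a mirror, namely those transforming by the orientation character of $\langle\Gamma,r\rangle$.

In the next two theorems, $X$ is a compact congruence arithmetic $3$-manifold defined by a quadratic form over a totally real field. The manifolds of \cite{Hou} are of this kind.

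\begin{theorem}\label{flat}
Let $Y$ be a totally geodesic disc that does not lie in a mirror, and let $\varepsilon>0$. Every Hecke-Maass form $\psi$ on $X$ with sufficiently large $\lambda$ satisfies
\[
\|\psi\|_{L^2(Y)}\gg(\log\lambda)^{-2-\varepsilon}.
\]
The constants depend on $X$ and $\varepsilon$, and are locally uniform in $Y$.
\end{theorem}

In particular, the decay in \eqref{hou} comes from cancellation and not from smallness of $\psi|_Y$. A lower bound survives when $Y$ is bent.

\begin{theorem}\label{curved}
Let $Y$ and $\varepsilon$ be as above. There is a $C^\infty$-neighborhood of $Y$ such that, for every smooth disc $Y'$ in it and every Hecke-Maass form with $\lambda$ sufficiently large in terms of $Y'$,
\[
\|\psi\|_{L^2(Y')}\gg_{Y'}\lambda^{-\varepsilon}.
\]
For each $\varepsilon$, this bound holds for a $C^\infty$-open and $C^1$-dense set of immersions of any compact surface into $X$.
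\end{theorem}

We know of no earlier polynomial lower bound, valid for all forms, on a non-closed plane or a curved surface in a compact hyperbolic $3$-manifold.

Both theorems follow from a result that does not involve Hecke operators. Admissible planes are defined in Section \ref{planes}. For any $X$, all but countably many planes are admissible. If $X$ is arithmetic and defined by a quadratic form, every plane other than a mirror is admissible. By an \emph{observable} we mean a semiclassical pseudodifferential operator whose principal symbol is not identically zero on the unit cosphere bundle.

\begin{theorem}\label{main}
Let $X$ be a compact oriented hyperbolic manifold of dimension $n\ge2$. Let $Y$ be a disc in an admissible plane, and let $\varepsilon>0$.
\begin{enumerate}
\item[(a)] There is an observable $A$ such that, uniformly for totally geodesic discs $Y'$ near $Y$, all eigenfunctions with large $\lambda$ satisfy
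\[
\|A\psi\|_2\ll(\log\lambda)^{2+\varepsilon}\|\psi\|_{L^2(Y')}+\lambda^{-1}.
\]
\item[(b)] For every smooth disc $Y'$ in a $C^\infty$-neighborhood of $Y$, there is an observable $A$ such that all eigenfunctions with large $\lambda$ satisfy
\[
\|A\psi\|_2\ll_{Y'}\lambda^{\varepsilon}\big(\|\psi\|_{L^2(Y')}+\lambda^{-1/2}\big).
\]
\end{enumerate}
\end{theorem}

The left-hand sides are $\gg1$ for any family whose semiclassical measures have full support. For admissible planes, the bounds of Theorems \ref{flat} and \ref{curved} therefore hold for \emph{all} eigenfunctions in two further cases. One is $n=2$, by Dyatlov and Jin \cite{DJ}. The other is that of a manifold with no proper compact immersed totally geodesic submanifold of dimension at least $2$, by Kim and Miller \cite{KM}.

\medskip

The expected lower bound is a constant, and we fall short of it. Removing the logarithm by our method would require a spectral gap for dense subgroups with possibly transcendental entries, which is an open problem. We do not treat every curved hypersurface, and we do not improve the exponent in \eqref{hou}.

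\subsection{Outline of the proof}

If $\psi$ is small on $Y$, then it is almost odd under $r$, microlocally along the geodesics that cross $Y$. It is also invariant under $\Gamma$. Hence it is almost invariant, up to sign, under any word in $\Gamma$ and $r$ in which $r$ is applied only to geodesics crossing $Y$. We call such words valid. We shall find a valid word of length $(\log\lambda)^{2+\varepsilon}$ that translates by a fraction of a wavelength. Such a translation changes the phase of a wave, so $\psi$ must be microlocally small.

The main difficulty is that a word is valid only on a set that shrinks as the word grows. Density of $\langle\Gamma,r\rangle$ is therefore not enough. In Section \ref{density} we show that the words valid on one fixed open set are dense near the identity. We form a graph on the frame bundle whose edges are the valid reflections. Using a Galois conjugate of $r$ and ping-pong, in the manner of Tits \cite{Ti}, we find a forest of large average degree in this graph. A counting argument from the theory of cost \cite{Le} then gives an infinite component.

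The short words are constructed in Section \ref{words} by the Solovay-Kitaev procedure \cite{DN}, arranged so that all partial products stay near the identity. Commutators were used to obtain weak spectral gaps on compact groups by Dolgopyat \cite{Do}; see also Varj\'u \cite{Va}.

For a curved hypersurface the reflection is a nonlinear symplectic map, and the words no longer lie in a Lie group. In Section \ref{nonlinear} we take commutators on a shrinking sequence of balls in phase space. Iterated commutators of maps close to the identity go back to Ghys \cite{Gh}. We need to prescribe their sizes and directions down to the quantum scale.

\section{Notation}

We write $A\ll B$ if $|A|\le CB$ for a constant $C$ independent of $\psi$, and $A\asymp B$ if $A\ll B\ll A$.

\subsection{Lie groups and algebras}

Let $V$ be a real quadratic space of signature $(n,1)$, with bilinear form $\langle\cdot,\cdot\rangle$ and orthonormal basis $e_0,\dots,e_n$, where $e_0\in\BH^n$. Let $G\subset\mathrm{O}(V)$ be the full isometry group of $\BH^n$, so that $\Gamma\subset G^\circ$. Its Lie algebra $\fg$ is simple as a real Lie algebra. We norm $\fg$ so that the elements $E_{ij}=e_i\wedge e_j$ with $i<j$ are orthonormal. For distinct $i,j,k$,
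\begin{equation}\label{bracket}
[E_{ik},E_{kj}]=\pm E_{ij}.
\end{equation}

Let $\xi_0$ be the unit covector at $e_0$ in the direction $e_1$. Let $\ell_0$ be its oriented geodesic, and $M\simeq\mathrm{O}(n-1)$ its stabilizer. The translations along $\ell_0$ are $a_t=\exp(tH)$, where $H=\pm E_{01}$. The null vectors $e_\pm=e_0\pm e_1$ satisfy $a_te_\pm=e^{\pm t}e_\pm$. We think of $x\in G$ as a frame based at $xe_0$, with geodesic $x\ell_0$.

\subsection{Planes and valid words}\label{planes}

Fix a countable field $k\subset\BR$ and a $k$-structure on the quadratic space $V$ that is preserved by a finite index subgroup of $\Gamma$. These exist because $\Gamma$ is finitely generated. If $X$ is arithmetic and defined by a quadratic form over $F$, we take the given structure over $k=F$.

Let $P$ be the plane orthogonal to a unit vector $v$, and let $r$ be its reflection. We call $P$ \emph{admissible} if one of the following holds:
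\begin{enumerate}
\item[(I)] the line $\BR v$ is not defined over $k$;
\item[(II)] $r$ commensurates $\Gamma$, and $P$ is not a mirror.
\end{enumerate}
In the arithmetic case just mentioned, every $F$-rational reflection commensurates $\Gamma$. Thus every plane other than a mirror is admissible.

For a disc $Y\subset P$, define the open set
\[
\cO=\{x\in G: x\ell_0\text{ meets the interior of }Y\text{ transversally}\}.
\]
It is invariant under $r$ on the left, and under $M$ and $a_t$ on the right. The letter $\cK$ will denote a compact subset of $\cO$ with $r\cK=\cK$.

A word with letters in $\Gamma\cup\{r\}$ acts on $x\in G$ by successive left multiplications. It is \emph{valid} at $x$ if each letter $r$ is applied at a point of $\cO$. It is \emph{$\cK$-valid} if these points lie in $\cK$. We say that $g\in G$ is valid, or $\cK$-valid, on $U\subset G$ if a single word with product $g$ is so at every point of $U$. If $g$ is $\cK$-valid on $U$, then $g^{-1}$ is $\cK$-valid on $gU$.

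\subsection{Semiclassical traces}

Put $h=((n-1)^2/4+\lambda^2)^{-1/2}$. We use the calculus of \cite{Zw}, with Weyl quantization $\Op$. Observables and cutoffs are compactly microlocalized and have compactly supported kernels.

Let $w$ solve $(h^2\Delta+1)w=0$ on $\BH^n$ and be bounded in $L^2_{\mathrm{loc}}$ uniformly in $h$. Let $S$ be a co-oriented smooth hypersurface, with Fermi coordinates $(y,s)$ and dual variables $(\zeta,\sigma)$. A point $(y,\zeta)\in T^*S$ with $|\zeta|<1$ determines two oriented geodesics $\ell^\pm(y,\zeta)$, given by $\sigma=\pm(1-|\zeta|^2)^{1/2}$. We define $w_S^\pm$ by cutting off $w$ microlocally to $\pm\sigma>0$ and restricting to $S$. These traces are well defined modulo $O(h^\infty)$, microlocally on compact subsets of $\{|\zeta|<1\}$. We use three standard facts on such compact sets.

\begin{enumerate}
\item[(T1)] Microlocally, $w|_S=w_S^++w_S^-$.
\item[(T2)] We have $\|Bw_S^\pm\|\ll1$ for every cutoff $B$. If $B$ is elliptic on $U$, and every unit covector in $\WF(A)$ lies on a geodesic of $\ell^\pm(U)$, then $\|Aw\|\ll\|Bw_S^\pm\|+O(h^\infty)$.
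\item[(T3)] Call the half-density $\Op((1-|\zeta|^2)^{1/4})w_S^\pm$ the normalized trace. If a family of geodesics crosses two hypersurfaces transversally, the two normalized traces are related microlocally by a Fourier integral operator associated to the Poincar\'e map. Relative to the canonical half-density, its principal symbol is locally constant and has modulus one.
\end{enumerate}

Fact (T1) holds because $w$ is microlocalized on the unit cosphere bundle. For the others, one factors the equation near a transversal covector into an elliptic operator times $hD_s-\Lambda(s,y,hD_y)$. One then applies the energy estimate and the WKB parametrix to this evolution equation \cite[Chapters 7 and 10--12]{Zw}. The normalization in (T3) comes from the transport equation $\operatorname{div}(a^2\nabla\phi)=0$ for $ae^{i\phi/h}$.

\section{Lower bounds}

In this section we prove Theorem \ref{main}(a) from two propositions, which are established in Sections \ref{density} and \ref{words}.

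\begin{proposition}\label{dense}
Let $Y$ be a disc in an admissible plane. There are $x_0\in G$ and a compact neighborhood $W$ of the identity such that
\[
\{g\in G: g\text{ and }g^{-1}\text{ are valid on }Wx_0\}
\]
is dense in a neighborhood of the identity.
\end{proposition}

\begin{proposition}\label{short}
Let $W\subset G$ be a neighborhood of the identity, and let $\varepsilon>0$. For each sufficiently small $\delta_0$ there is $\delta_1>0$ with the following property. Let $D\subset G$, and suppose that every $Z\in\fg$ with $\|Z\|\le\delta_0$ is within $\delta_1/4$ of $\log s$ for some $s\in D$. Then, whenever $\|Z\|\le\delta\le\delta_0$, there are $s_1,\dots,s_N\in D\cup D^{-1}$ such that
\[
N\le(\log1/\delta)^{2+\varepsilon},\qquad s_i\cdots s_1\in W\quad(1\le i\le N),\qquad\|\log(s_N\cdots s_1)-Z\|\le\delta/4.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(a)]
After changing the base frame, we may assume that $x_0=1$ in Proposition \ref{dense}. Choose a finite set $D$ as in Proposition \ref{short}, with room to spare, whose elements and their inverses are valid on $W$. The finitely many words involved are $\cK$-valid on $W$ for a single $\cK$.

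Let $Q$ be elliptic at $\xi_0$ and microlocalized in a small neighborhood of it. Define
\[
\Psi(x)=Q(\psi\circ x)\in L^2(\BH^n),\qquad x\in G.
\]
Then $\Psi(\gamma x)=\Psi(x)$ for $\gamma\in\Gamma$. Put $w=\psi+\psi\circ r$. The reflection exchanges the two traces on $P$, so (T1) gives $w_P^\pm=\psi|_P$ microlocally. If $\WF(Q)$ is small enough, the unit covectors in $\cK\cdot\WF(Q)$ lie on a compact family of geodesics crossing the interior of $Y$ transversally. Hence (T2) gives
\begin{equation}\label{step}
\|\Psi(rx)+\Psi(x)\|=\|Q(w\circ x)\|\ll\|\psi\|_{L^2(Y)}+h^2,\qquad x\in\cK.
\end{equation}

Apply Proposition \ref{short} with $\delta=h$ and $Z=hH$. We obtain $g=\exp(hZ')$ with $\|Z'-H\|\le1/4$. It is the product of a word that is $\cK$-valid at $1$ and contains $O((\log\lambda)^{2+\varepsilon})$ reflections. Summing \eqref{step} along this word gives, for one choice of sign,
\[
\|Q(\psi\circ g\pm\psi)\|\ll(\log\lambda)^{2+\varepsilon}\big(\|\psi\|_{L^2(Y)}+h^2\big).
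\]
Regard $Z'$ as a Killing field. The operator $f\mapsto Q(f\circ g\pm f)$ is pseudodifferential, uniformly in $Z'$. Its principal symbol is that of $Q$ times $e^{i\xi(Z')}\pm1$. The number $\xi_0(Z')$ is the $H$-coordinate of $Z'$, so it lies in $[3/4,5/4]$. Thus the operator is uniformly elliptic on a fixed neighborhood of $\xi_0$. The elliptic estimate proves (a) for $Y'=Y$, with any $A$ microlocalized in that neighborhood.

For the uniformity, shrink $Y$ slightly, so that every nearby disc contains $bY$ for some $b\in G$ near $1$. Replace $r$ by $brb^{-1}$ and $\cO$ by $b\cO$. Our finitely many words remain valid on $W$, and their products still satisfy the hypothesis of Proposition \ref{short}. The bound \eqref{step} is uniform in $b$, as one sees by applying (T2) to $\psi\circ b+\psi\circ b\circ r$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{flat} and \ref{curved}, assuming Theorem \ref{main}]
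Shem-Tov and Silberman proved that the microlocal lifts of Hecke-Maass forms on $X$ converge to the Liouville measure \cite[Theorem 1 and its proof]{SS}. Hence $\|A\psi\|_2\gg1$ for every observable $A$ and large $\lambda$. This gives the stated bounds, where we may assume $\varepsilon<1/2$.

It remains to prove the density statement. Near an interior point, write a given surface as a graph over its tangent plane. Multiplying the graphing function by a cutoff that vanishes on a ball of radius $\rho$ changes it by $O(\rho)$ in $C^1$. The new surface contains a totally geodesic disc, and after a slight tilt the plane of this disc is admissible. The bound then holds on a $C^\infty$-neighborhood of the new surface.
\end{proof}

\section{Density of valid words}\label{density}

In this section we prove Proposition \ref{dense}. For each $\cK$, let $\mathcal G(\cK)$ be the graph with vertex set $\Gamma\backslash G$ that has one edge from $\Gamma x$ to $\Gamma rx$ for each pair $\{x,rx\}\subset\cK$. It has no loops, because $r$ reverses orientation. The degree of $\Gamma x$ is $\#(\Gamma x\cap\cK)$.

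\subsection{An infinite component}

\begin{lemma}\label{caseI}
In case \textup{(I)}, some $\mathcal G(\cK)$ has an infinite component.
\end{lemma}

\begin{proof}
An infinite component for a finite index subgroup projects to an infinite connected set. We may therefore assume that $\Gamma$ preserves the $k$-structure. Choose an automorphism of $\BC$ over $k$ that moves the line $\BC v$. It fixes every element of $\Gamma$. It sends $r$ to the reflection $r'$ in a unit vector $v'\in V\otimes\BC$ that is not proportional to $v$. Put $m(x)=x^{-1}rr'x$, and let $\cN$ be the set of $x\in G$ for which the four numbers
\[
\langle m(x)e_\epsilon,e_{\epsilon'}\rangle=\langle r'xe_\epsilon,rxe_{\epsilon'}\rangle,\qquad\epsilon,\epsilon'\in\{+,-\},
\]
are nonzero. This set is open and invariant under $a_t$ on the right.

We claim that $\cN$ is dense. By analyticity, it suffices to show that none of the four functions vanishes identically on a component of $G$. For $\epsilon\ne\epsilon'$ this is clear, since $xe_+$ and $xe_-$ point in an arbitrary pair of distinct null directions. For $\epsilon=\epsilon'$, note that a null vector $e$ satisfies
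\[
\langle r'e,re\rangle=-2\langle e,v\rangle^2-2\langle e,v'\rangle^2+4\langle v,v'\rangle\langle e,v\rangle\langle e,v'\rangle.
\]
The right-hand side is a nonzero quadratic form of rank at most $2$. As $n+1\ge3$, it is not a multiple of $\langle e,e\rangle$, and so it does not vanish on the light cone. This proves the claim.

Choose $y_0\in\cO\cap\cN\cap r\cN$ based at a point of $P$. By avoiding countably many geodesics, we may arrange that $y_0a_ty_0^{-1}\notin\langle\Gamma,r\rangle$ for all $t\neq0$. Let $C\subset\cO\cap\cN$ be a compact neighborhood of $\{y_0,ry_0\}$ among the frames based on $P$, with $rC=C$.

Fix a Hermitian norm for which the eigenspaces of $a_t$ are orthogonal and $\|e_\pm\|=1$. By compactness there are $\kappa>0$ and $0<\delta<1/2$ with the following property. If $y\in C$ and $z=e_\pm+z_1$ with $\|z_1\|\le\delta$, then both the $e_+$- and the $e_-$-coordinate of $m(y)z$ have modulus at least $\kappa$. Also $m(y)z$ is bounded. Hence there is $T_0$ such that, for $|s|\ge T_0$,
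\begin{equation}\label{pingpong}
a_sm(y)z=c\,(e_{\operatorname{sgn}s}+z_2),\qquad|c|\ge2,\quad\|z_2\|\le\delta.
\end{equation}
Keeping $T_0$ fixed, we now shrink $C$ so that
\begin{equation}\label{return}
\gamma ya_s=y',\quad y,y'\in C,\quad 1\neq\gamma\in\Gamma\qquad\Longrightarrow\qquad|s|\ge T_0.
\end{equation}
This is possible, since otherwise compactness would give such a relation with $y,y'\in\{y_0,ry_0\}$. The choice of $y_0$ would force $s=0$, and then $\gamma\in\{1,r\}$, which is impossible.

Let $\cK=\{ya_t:y\in C,\ 0\le t\le T\}$. We claim that $\mathcal G(\cK)$ is a forest. A cycle would give $x_1,\dots,x_l\in\cK$ and $\gamma_i\in\Gamma\setminus\{1\}$ with $x_{i+1}=\gamma_irx_i$, where indices are taken modulo $l$. Then $\gamma_lr\cdots\gamma_1r=1$. Galois conjugation gives $\gamma_lr'\cdots\gamma_1r'=1$. Since $\gamma_ir'=x_{i+1}m(x_i)x_i^{-1}$, this says that $m(x_l)\cdots m(x_1)=1$. Write $x_i=y_ia_{t_i}$ with $y_i\in C$, and put $s_i=t_{i+1}-t_i$. We obtain
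\[
a_{s_l}m(y_l)\cdots a_{s_1}m(y_1)=1.
\]
On the other hand, $\gamma_i(ry_i)a_{-s_i}=y_{i+1}$, so $|s_i|\ge T_0$ by \eqref{return}. By \eqref{pingpong}, the product sends $e_+$ to a vector of norm at least $2^l(1-\delta)>1$. This contradiction proves the claim.

Suppose that all components are finite. Then the average degree on each component is less than $2$. The edges are given by left translations, which preserve Haar measure, so averaging a function over components does not change its integral. Therefore
\[
\vol(\cK)=\int_{\Gamma\backslash G}\deg\ \le\ 2\vol(\Gamma\backslash G).
\]
But a geodesic transversal to $P$ meets it only once, so $\vol(\cK)$ is a positive multiple of $T$. This is a contradiction for large $T$.
\end{proof}

\begin{lemma}\label{caseII}
In case \textup{(II)}, some $\mathcal G(\cK)$ has an infinite component.
\end{lemma}

\begin{proof}
The group $\Lambda=\langle\Gamma,r\rangle\cap G^\circ$ is not discrete. The Lie algebra of its closure is normalized by $\Gamma$, so it equals $\fg$ by the Borel density theorem. Thus $\Lambda$ is dense in $G^\circ$.

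The group $\Gamma'=\Gamma\cap r\Gamma r$ is a lattice. By Moore's theorem, $a_t$ is ergodic on each component of $\Gamma'\backslash G$. Hence for almost every $x$ there is $\gamma\in\Gamma'$ with $\gamma x\in\cO$. Since $\Gamma r\gamma x=\Gamma rx$, the vertices $\Gamma x$ and $\Gamma rx$ are adjacent for large $\cK$.

Suppose that all components of all the graphs are finite, and let $\cK$ exhaust $\cO$. Up to a null set, the orbit relation of $\Lambda$ restricted to a fundamental domain for $\Gamma$ is then an increasing union of finite equivalence relations. The translation action of $\Lambda$ on $G^\circ$ is therefore amenable. However, Zimmer \cite{Zi} proved that if a countable dense subgroup of a connected Lie group acts amenably by translations, then the Lie group is solvable. This is a contradiction.
\end{proof}

\subsection{Small translations in all directions}

\begin{proof}[Proof of Proposition \ref{dense}]
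For $x\in G$, let $L(x)$ be the set of $Z\in\fg$ with the following property. There are $\cK$, a neighborhood $U$ of $x$, and $t_0>0$ such that each $\exp(tZ)$ with $|t|\le t_0$ is a limit of elements that are $\cK$-valid on $U$. If $Z\in L(x)$, then $Z\in L(x')$ for all $x'$ near $x$. The invariance of $\cO$ gives
\begin{equation}\label{equiv}
L(\gamma xba_t)=\Ad(\gamma)L(x),\qquad\gamma\in\Gamma,\ b\in M,\ t\in\BR.
\end{equation}

We first show that some $L(x)$ is nonzero. By the two lemmas and the compactness of $\Gamma\backslash G$, there are distinct points $x_j\to x$ in $G$ joined to each other by $\cK$-valid words. Put $g_j=x_{j+1}x_j^{-1}$, so that $1\ne g_j\to1$. Choose a compact neighborhood $\Omega$ of the identity with $\cK\Omega\subset\cO$. Then $g_j$ is $\cK\Omega$-valid on $x_j\Omega$, which contains a fixed neighborhood of $x$ for large $j$. If $t_0$ is small, all powers $g_j^N$ with $|N|\,\|\log g_j\|\le2t_0$ are $\cK\Omega$-valid on a smaller fixed neighborhood. Hence any limit point of $\log g_j/\|\log g_j\|$ lies in $L(x)$.

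Choose $x_0$ so that the span $E$ of $L(x_0)$ has maximal dimension. Then $L(x)$ spans $E$ for all $x$ near $x_0$. For a dense set of these $x$, the geodesic $x\ell_0$ is closed in $X$. That is, $\gamma=xba_tx^{-1}\in\Gamma$ for some $b\in M$ and $t>0$. By \eqref{equiv}, $\Ad(\gamma)E=E$.

The eigenvalues of $\Ad(\gamma)$ have moduli $e^t$, $1$ and $e^{-t}$ on the three eigenspaces of $\ad(\Ad(x)H)$. Thus $E$ is the sum of its intersections with these spaces, and $[\Ad(x)H,E]\subset E$. By continuity this holds for all $x$ near $x_0$. The vectors $\Ad(x)H$ span $\fg$, by analyticity and simplicity. Hence $E$ is a nonzero ideal, and $E=\fg$.

Take a basis $Z_1,\dots,Z_N$ of $\fg$ in $L(x_0)$. The products $\exp(t_1Z_1)\cdots\exp(t_NZ_N)$ with small $t_i$ fill a neighborhood of the identity. Each is a limit of elements valid on a fixed neighborhood of $x_0$. After we shrink both neighborhoods, the inverses of these elements are valid as well.
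\end{proof}

\section{Construction of short words}\label{words}

\begin{proof}[Proof of Proposition \ref{short}]
The constants $C$ and $C_i$ below depend only on $n$. Fix a large integer $p$, let $\delta_0$ be small in terms of $p$, and put $\delta_1=\delta_0^{2^p}$. Say that a scale $\delta$ is \emph{reached} if each $Z$ with $\|Z\|\le\delta$ is within $\delta/4$ of the logarithm of a word in $D\cup D^{-1}$. The scales in $[\delta_1,\delta_0]$ are reached by single letters. We reach the others recursively, using two observations.

First, suppose that the scales $t,t/2,\dots,t/2^{j}$ are reached, and let $\|Z\|\le t$. Suppose that $\exp Z=g\exp R$ with $\|R\|\le2^{-i}t$. Choose a word $g'$ with $\|\log g'-R\|\le2^{-i}t/4$. Then $\exp Z=gg'\exp R'$ with $\|R'\|\le2^{-i-1}t$. Starting from $g=1$, we find a product $g$ of $j$ words with $\|\log g-Z\|\le2^{1-j}t$.

Second, say that $g$ has type $(t,\kappa)$ in the direction $E\in\{\pm E_{ij}\}$ if $\|\log g-tE\|\le\kappa t$. Let $t\le\kappa\le1$, and suppose that we have elements of type $(t,\kappa)$ in all directions. By \eqref{bracket} and the Baker-Campbell-Hausdorff formula, their commutators give elements of type $(t^2,C_0\kappa)$ in all directions. Provided $C_0^p\kappa\le1$, after $p$ steps we have elements of type $(t^{2^p},C_0^p\kappa)$, each with $4^p$ factors.

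Now let $\delta<\delta_1$. Choose $C_1,C_2\geq1$ so that each $Z$ with $\|Z\|\le\delta$ is within $\delta/8$ of a sum of at most $C_2$ vectors $\pm(\delta/C_1)E_{ij}$. Put
\[
t=(\delta/C_1)^{2^{-p}}<\delta_0,\qquad\kappa=(16C_2C_0^p)^{-1},
\]
and take $j=O(p)$ with $2^{1-j}\le\kappa$. The two observations give a product whose logarithm is within $\delta/8+\delta/16+O(\delta^2)\le\delta/4$ of $Z$. Thus $\delta$ is reached by concatenating at most $Cp4^p$ words, or their inverses, from scales $\delta'\in[2^{-j}t,t]$. Since $\delta_0$ is small,
\begin{equation}\label{scales}
\log1/\delta'\le2^{1-p}\log1/\delta.
\end{equation}
In particular, the recursion terminates. If $p$ is so large that $Cp4^p\le2^{(p-1)(2+\varepsilon)}$, the bound on the length follows by induction.

It remains to control the partial products. We measure their distance to the identity in a right-invariant metric. Each word in the concatenation has product within $O(t)$ of the identity. If a word is split as $ab$, the corresponding partial product of its inverse is $a^{-1}=b(ab)^{-1}$. Hence one step of the recursion increases the largest distance of a partial product by $O_p(t)$. By \eqref{scales}, the successive values of $t$ along a branch of the recursion differ by factors of at least $2$, and all are below $\delta_0$. All partial products are therefore within $O_p(\delta_0)$ of the identity, and they lie in $W$ if $\delta_0$ is small.
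\end{proof}

\section{Estimates for curved hypersurfaces}\label{nonlinear}

In this section we prove Theorem \ref{main}(b). As before, we take $x_0=1$ in Proposition \ref{dense}.

\subsection{Outline of the section}

We replace $\psi$ by its trace $u$ on a transversal to $\ell_0$. The valid words give approximate symmetries of $u$. One of these has a hyperbolic fixed point, and the others are nearly translations. Lemma \ref{levels} produces much smaller translations on slowly shrinking balls around the fixed point. Lemma \ref{transport} uses them to compare the mass of $u$ on consecutive balls. On the last ball a translation acts by a nonconstant phase, which forces the mass there to be small.

\subsection{Quantization of maps close to the identity}

Put $d=n-1$. Let $B(z,s)$ denote a ball in $\BR^{2d}$, and let $B_s=B(0,s)$. Fix $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and write
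\[
\|u\|_{B(z,s)}=\big\|\Op\big(\chi((\cdot-z)/s)\big)u\big\|_2.
\]

A symplectic map $v:B_4\to\BR^{2d}$ close to the identity has a generating function $y\cdot\zeta+f(y,\zeta)$. We normalize $f(0)=0$, cut off $f$ outside $B_3$, and define
\[
F_vu(y)=(2\pi h)^{-d}\iint e^{i((y-y')\cdot\zeta+f(y,\zeta))/h}\det(I+\partial_y\partial_\zeta f)^{1/2}u(y')\,dy'\,d\zeta.
\]
We use the calculus of these operators \cite[Chapters 4, 10 and 11]{Zw}, \cite[\S25.3]{Ho} in the following form. Up to errors $O(h^{1/2})$ in operator norm:
\begin{itemize}
\item $F_v$ is unitary, and $\Op(a)F_v=F_v\Op(a\circ v)$ for $a$ supported in $B_2$;
\item microlocally on a ball in $B_2$, a product of operators $F_v^{\pm1}$ is a constant of modulus one times the operator attached to the composite map on that ball;
\item $\Op(a)\Op(a')=\Op(aa')$ and $\|\Op(a)\|\le\sup|a|$.
\end{itemize}
The errors involve only a fixed number $K=K(d)$ of derivatives of the maps and symbols. A translation of phase space is implemented by a unitary operator. So is the dilation $z\mapsto z/s$, provided that $h$ is replaced by $h/s^2$.

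\subsection{The initial symmetries}

We choose parameters in the following order. First, $m\ge K+5$ is an integer with $2n/(m-1)\le\varepsilon$. Next, $\theta>0$ is small in terms of $m$ and $n$. We put $\eta=\theta^{m-1}$ and take $\tau_0\le\theta/2$. Then we choose finitely many valid words, and finally the neighborhood of $Y$.

Let $S$ be the plane through $e_0$ orthogonal to $\ell_0$. Normal coordinates on $S$ identify the oriented geodesics near $\ell_0$ with a neighborhood of $0$ in $T^*\BR^d$. The group $G$ acts transitively on oriented geodesics by symplectic maps. The vector field of $H$ vanishes at $0$. By the Jacobi equation, its linear part is the orthogonal map $R(y,\zeta)=-(\zeta,y)$.

After a fixed dilation, we may assume that $B_5\subset W\ell_0$ and that the field of $H$ has $C^{m+1}(B_5)$-norm $O(1)$. We may also assume that each $a\in\BR^{2d}$ with $|a|\le1$ is the value at $0$ of a field $Z_a\in\fg$ with $\|DZ_a\|_{C^{m-1}(B_5)}\le1/2$. Let $u\in L^2(\BR^d)$ be the normalized trace of $\psi$ on $S$, cut off microlocally outside $B_5$. Its semiclassical parameter is now $h_0\asymp h$, and $\|u\|_2\ll1$ by (T2).

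Take a word that is valid on $W$ and has product near $1$. Replace each letter $r$ by the reflection of geodesics in $Y'$. For $Y'$ near $Y$, this gives a symplectic map $v$ on $B_5$. As $Y'\to Y$, it tends in $C^\infty$ to the action of the original product. By (T1), the normalized traces on $Y'$ before and after a reflection are negatives of each other, up to $O(\|\psi\|_{L^2(Y')}+h)$. Combining this with (T3) and the $\Gamma$-invariance of $\psi$ gives
\begin{equation}\label{initial}
\|F_vu-cu\|_{B_1}\ll\|\psi\|_{L^2(Y')}+h^{1/2}\qquad\text{for some }|c|=1.
\end{equation}

By Proposition \ref{dense}, we may apply this to a word whose product is very close to $a_\eta$. The resulting map $g$ has a nondegenerate fixed point as close to $0$ as we wish, and we move the origin there. Then
\begin{equation}\label{g}
g=\id+\eta\Phi,\qquad\Phi(0)=0,\qquad\|D\Phi(0)-R\|\le\tfrac1{100},\qquad\|\Phi\|_{C^{m+1}(B_4)}\ll1.
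\end{equation}
We also apply it to words very close to $\exp(\tau_0Z_a)$, for $a$ in a fine finite net of the unit ball. For each $|a|\le1$, this gives a map $v$ satisfying \eqref{initial} and, with $\tau=\tau_0$,
\begin{equation}\label{v}
|v(0)-\tau a|\le\tau/4,\qquad\|Dv-I\|_{C^{m-1}(B_4)}\le\tau.
\end{equation}
These finitely many conditions determine the neighborhood of $Y$. From now on $Y'$ is fixed in it.

\subsection{Symmetries at smaller scales}

The coordinates of \emph{level $j$} are obtained by the dilation $z\mapsto\theta^{-j}z$. In these coordinates $u$ becomes a function $u_j$ with parameter $h_j=\theta^{-2j}h_0$, and
\begin{equation}\label{zoom}
\|u_{j+1}\|_{B_1}=\|u_j\|_{B_\theta}.
\end{equation}
As $\Phi(0)=0$, the bounds \eqref{g} hold at every level. Put $\tau_j=(2\theta^{m-2})^j\tau_0$, and let $J$ be the least integer with $\tau_J\le h_J$. Since $\tau_j/h_j=(2\theta^m)^j\tau_0/h_0$, for large $\lambda$ we have
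\begin{equation}\label{J}
2\theta^m\le\tau_J/h_J\le1,\qquad\theta^{-J}\ll h^{-1/(m-1)}.
\end{equation}
In particular $h_J\to0$. With $C_*$ a large constant independent of $j$ and $\psi$, put
\[
\mathcal E_j=C_*13^j\big(\|\psi\|_{L^2(Y')}+h_j^{1/2}\big).
\]
We call $v$ a \emph{symmetry of level $j$} if $\|F_vu_j-cu_j\|_{B_1}\le\mathcal E_j$ for some $|c|=1$.

\begin{lemma}\label{levels}
For $0\le j\le J$, the map $g$ is a symmetry of level $j$. For every $|a|\le1$ there is a symmetry $v$ of level $j$ satisfying \eqref{v} with $\tau=\tau_j$.
\end{lemma}

\begin{proof}
The case $j=0$ was proved above. Assume the statement at level $j$, and write $\tau=\tau_j$. In the estimates for maps below, implied constants depend only on $m$ and $n$, and norms are taken on $B_3$, or on $B_2$ after composing with $v^{-1}$.

Let $v=\id+U$ satisfy \eqref{v}, so that $\|U\|_{C^m}\ll\tau$. Then $gvg^{-1}=\id+\widetilde U$, where
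\[
\widetilde U=\big(U+\eta(\Phi\circ v-\Phi)\big)\circ g^{-1}.
\]
The mean value theorem gives $\|\Phi\circ v-\Phi\|_{C^m}\ll\tau$ and $\|U\circ g^{-1}-U\|_{C^{m-1}}\ll\eta\tau$. The commutator $w=gvg^{-1}v^{-1}$ equals $\id+(\widetilde U-U)\circ v^{-1}$. Hence
\begin{equation}\label{w}
\|w-\id\|_{C^{m-1}}\ll\eta\tau,\qquad\|w-\id\|_{C^m}\ll\tau.
\end{equation}
Moreover, $(\widetilde U-U)(0)=\eta\Phi(v(0))$, so $w(0)=\eta D\Phi(0)v(0)+O(\eta\tau^2)$. It follows that
\[
|w(0)-\eta\tau Ra|\le\eta\tau/3.
\]

Thus the vectors $w(0)/\eta\tau$ come within $1/3$ of every point of the unit ball. Given $|a'|\le1$, we choose three of them in succession, each time approximating the point of the unit ball nearest to what remains of $2a'$. The remainders have norms at most $4/3$, $2/3$ and $1/3$. The product $w'$ of the three commutators therefore satisfies
\[
|w'(0)-2\eta\tau a'|\le\eta\tau/3+O(\eta^2\tau^2)\le\eta\tau/2,
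\]
as well as \eqref{w}.

At level $j+1$ this map is $v'(z)=\theta^{-1}w'(\theta z)$. Since $\tau_{j+1}=2\eta\tau/\theta$, it satisfies the first condition in \eqref{v}. The derivatives of $v'-\id$ of orders $1$ to $m-1$ are $O(\eta\tau)$. Those of order $m$ are $O(\theta^{m-1}\tau)=O(\eta\tau)$. As $\eta\tau=\theta\tau_{j+1}/2$, the second condition holds for small $\theta$.

Finally, $w'$ is a product of twelve symmetries of level $j$ and their inverses, all close to the identity. Telescoping and the calculus give
\[
\|F_{v'}u_{j+1}-cu_{j+1}\|_{B_1}\le12\mathcal E_j+O(h_{j+1}^{1/2}).
\]
This is at most $\mathcal E_{j+1}$ if $C_*$ is large. The same argument with a single factor applies to $g$.
\end{proof}

\begin{lemma}\label{transport}
There is $C_d$, depending only on $d$, such that for $2\le j\le J$ and $z'\in B_1$,
\[
\|u_j\|_{B_1}\le C_d\theta^{-2d}\|u_j\|_{B(z',\theta)}+O(\mathcal E_j).
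\]
The implied constant is independent of $j$ and $z'$.
\end{lemma}

\begin{proof}
The numbers $\tau_i\theta^{i-j}$ decrease in $i$ with ratio $2\theta^{m-1}$. They exceed $\tau_0$ at $i=0$ and are at most $\tau_0$ at $i=j-1$. Hence there is $i\le j-1$ with
\[
t:=\tau_i\theta^{i-j}\in[2\theta^{m-1}\tau_0,\tau_0].
\]
Write the symmetries of level $i$ in the coordinates of level $j$. On $B_5$ they satisfy
\[
\|Dv-I\|\le\theta t,\qquad|v(z)-z-ta|\le t/2,
\]
and their derivatives up to order $m$ are bounded. The cutoff of level $i$ equals $1$ on $B_{1/\theta}$. Therefore, for bounded families of symbols $b$ supported in $B_5$,
\begin{equation}\label{egorov}
\|\Op(b\circ v)u_j\|_2=\|\Op(b)u_j\|_2+O(\mathcal E_j).
\end{equation}

Start from $z\in B_2$ and apply these maps repeatedly, each time taking $a$ to be the unit vector pointing towards $z'$. Each step reduces the distance to $z'$ by at least $t/2$, until that distance is less than $t$. There are at most $6/t$ steps, so their number is bounded independently of $j$. The composite map has Lipschitz constant at most $(1+\theta t)^{6/t}\le2$. It therefore sends $B(z,\theta/4)$ into $B(z',\theta)$. Applying \eqref{egorov} at each step gives
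\[
\|u_j\|_{B(z,\theta/8)}\le\|u_j\|_{B(z',\theta)}+O(\mathcal E_j).
\]
To finish, we cover $B_2$ by $C_d\theta^{-2d}$ balls of radius $\theta/8$ and use a partition of unity.
\end{proof}

\subsection{The last scale}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $v$ be a symmetry of level $J$ satisfying \eqref{v} with $|a|=1$, and let $y\cdot\zeta+f$ be its generating function. Put $\varrho=\tau_J/h_J$ and $\varphi=f/h_J$. Then
\[
|\nabla\varphi(0)|\asymp\varrho,\qquad\|\nabla\varphi\|_{C^{m}}\ll\varrho\le1,
\]
with constants depending only on $m$ and $n$. Hence $F_v=\Op(e^{i\varphi})+O(h_J^{1/2})$.

Let $c$ be the constant in the definition of a symmetry. Consider the two points $\pm c_1\nabla\varphi(0)/|\nabla\varphi(0)|$, where $c_1>0$ is small and independent of $\theta$. The values of $e^{i\varphi}$ at these points differ by $\gg c_1\varrho$. At one of them, say $z'$, we therefore have $|e^{i\varphi}-c|\gg c_1\varrho$. As $\theta$ is small, this bound persists on $B(z',2\theta)$. By \eqref{J}, $\varrho$ is bounded below independently of $\psi$. Ellipticity now gives
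\[
\|u_J\|_{B(z',\theta)}\ll\mathcal E_J,
\]
and Lemma \ref{transport} gives $\|u_J\|_{B_1}\ll\mathcal E_J$.

We next apply Lemma \ref{transport} with $z'=0$, together with \eqref{zoom}, for $j=J-1,\dots,2$. We may assume that $13C_d\le\theta^{-1}$. Using $h_J^{1/2}\asymp\theta^{-J}h^{1/2}$ and $2d+2=2n$, we obtain
\[
\|u_2\|_{B_1}\ll(C_d\theta^{-2d})^J\mathcal E_J\ll\theta^{-2nJ}\big(\|\psi\|_{L^2(Y')}+h^{1/2}\big).
\]
By \eqref{J} and the choice of $m$, we have $\theta^{-2nJ}\ll\lambda^\varepsilon$. The left-hand side is the norm of a fixed cutoff, elliptic on a ball, applied to the trace of $\psi$ on $S$. By (T2) it controls $\|A\psi\|_2$ up to $O(h^\infty)$, for an observable $A$ independent of $\psi$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. 22 (2012).

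\bibitem{CTZ} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).

\bibitem{DN} C. Dawson and M. Nielsen, \emph{The Solovay-Kitaev algorithm}, Quantum Inf. Comput. 6 (2006).

\bibitem{Do} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. 130 (2002).

\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).

\bibitem{GL} J. Galkowski and M. L\'eautaud, \emph{Control from an interior hypersurface}, arXiv:1711.03939.

\bibitem{GZ} J. Galkowski and S. Zelditch, \emph{Lower bounds for Cauchy data on curves in a negatively curved surface}, arXiv:2002.09456.

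\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

\bibitem{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem{Hou} J. Hou, \emph{Bounds for the periods of eigenfunctions on arithmetic hyperbolic 3-manifolds over surfaces}, arXiv preprint, 2023.

\bibitem{KM} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem{Le} G. Levitt, \emph{On the cost of generating an equivalence relation}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{SS} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

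\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{TZ} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).

\bibitem{Va} P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. 18 (2013).

\bibitem{Ze} S. Zelditch, \emph{Kuznecov sum formulae and Szeg\H{o} limit formulae on manifolds}, Comm. Partial Differential Equations 17 (1992).

\bibitem{Zi} R. Zimmer, \emph{Amenable actions and dense subgroups of Lie groups}, J. Funct. Anal. 72 (1987).

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
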